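\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bA}{\mathbb A}
\newcommand{\jet}{\mathbf j}
\newcommand{\ws}{\mathrm{ws}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Relative Bogomolov Conjecture over Shimura Varieties]{The Height Inequality and the Relative Bogomolov Conjecture over Shimura Varieties}
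\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11G18, 11G50, 14K15}

\begin{abstract}
The height inequality of Gao and Habegger bounds the height of a fiber of an abelian scheme by the N\'eron--Tate height of a point on a given subvariety, up to an additive constant. We remove this constant when the family is parametrized by a Shimura curve, and we determine the largest Zariski open set on which the sharper inequality holds. More generally, we prove the Relative Bogomolov Conjecture for every abelian scheme over $\Qbar$ whose base dominates a special subvariety of the moduli space. The proof compares the Hecke translates of a subvariety at a $p$-adic place and at a complex place.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Bogomolov Conjecture, a theorem of Ullmo \cite{Ul} and S.~Zhang \cite{Zh1}, describes the points of small height on a subvariety of one abelian variety over $\Qbar$. Much less is known when the abelian variety moves.

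Let $\pi\colon\cA\to S$ be an abelian scheme of relative dimension $g\ge1$ over a smooth irreducible quasi-projective variety, all over $\Qbar$. Let $\hat h$ be the fiberwise N\'eron--Tate height of a symmetric relatively ample line bundle. Let $h_S\ge0$ be a height attached to an ample line bundle on a compactification of $S$. If $S$ is a curve and $X\subseteq\cA$ is an irreducible closed subvariety, then Gao and Habegger \cite[Theorem~1.4]{GH1} proved
\begin{equation}\label{eq:GH}
h_S(\pi(P))\le c\,\bigl(1+\hat h(P)\bigr)\quad\text{for all }P\in X^*(\Qbar).
\end{equation}
Here $X^*$ is the Zariski open complement of the generically special subvarieties in $X$. These are the subvarieties dominating $S$ whose geometric generic fiber is a union of sums of a torsion coset and a constant subvariety of the trace.

Inequality \eqref{eq:GH} says nothing about the infinitely many fibers with $h_S\le c$. The purpose of this paper is to remove the additive constant for the following families.

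\begin{definition}
We call $\cA\to S$ \textbf{of Shimura type} if, over a finite cover of a dense open subset of $S$, it is isogenous to the pullback of the universal abelian variety by a morphism whose image is Zariski dense in a special subvariety of the Siegel moduli space.
\end{definition}

We say that $X$ is \emph{small} if $\{P\in X(\Qbar):\hat h(P)\le\epsilon\}$ is Zariski dense in $X$ for all $\epsilon>0$. We say that $X$ \emph{generates} $\cA$ if it dominates $S$ and no component of its geometric generic fiber lies in a proper algebraic subgroup. A \emph{torsion point} is a point of finite order in its fiber.

\begin{theorem}\label{thm:RBC}
Let $\cA\to S$ be of Shimura type, with $S$ of any dimension. Let $X\subseteq\cA$ be an irreducible closed subvariety that dominates $S$.
\begin{enumerate}
\item[(i)] If $X$ generates $\cA$ and $\dim X<g$, then $X$ is not small.
\item[(ii)] The variety $X$ is small if and only if its torsion points are Zariski dense.
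\end{enumerate}
\end{theorem}

Part (i), for arbitrary abelian schemes, is the Relative Bogomolov Conjecture of Dimitrov, Gao, and Habegger \cite{DGH2}. It extends a conjecture of S.~Zhang \cite{Zh2} on sections of simple families over a curve. For curves in fibered products of elliptic curves it was proved by DeMarco and Mavraki \cite{DM}, and K\"uhne \cite{Ku} treated all subvarieties of such products. Its counterpart for torsion points is a theorem of Gao and Habegger \cite{GH2}. Theorem~\ref{thm:RBC} puts no condition on the simple factors or on their endomorphisms. It applies to Picard modular families and to Kuga--Satake families. It also gives Zhang's conjecture for all Shimura curves, including Mumford's families \cite{Mu} of fourfolds whose generic endomorphism ring is $\Z$.

Inequality \eqref{eq:GH} has itself been extended to non-degenerate subvarieties over any base by Dimitrov, Gao, and Habegger \cite{DGH1} and by Yuan and Zhang \cite{YZ}. These extensions keep the additive constant. The gap principles of Gao, Ge, and K\"uhne \cite{GGK} and of Lin, Lu, and Yap \cite{LLY} concern one fiber at a time, and the exceptional sets in the various fibers may have Zariski dense union in $X$.

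Let $X^\circ$ be the complement in $X$ of the Zariski closure of its torsion points. Here is our improvement of \eqref{eq:GH}.

\begin{theorem}\label{thm:height}
Let $\cA\to S$ be of Shimura type with $\dim S=1$, and let $X\subseteq\cA$ be an irreducible closed subvariety. There exists $c>0$ such that
\begin{equation}\label{eq:main}
1+h_S(\pi(P))\le c\,\hat h(P)\quad\text{for all }P\in (X^*\cap X^\circ)(\Qbar).
\end{equation}
Every Zariski open subset of $X$ on which such an inequality holds is contained in $X^*\cap X^\circ$.
\end{theorem}

For $S$ of any dimension, Theorem~\ref{thm:RBC} and \cite[Theorem~1.6]{DGH1} give \eqref{eq:main} on a dense open subset of $X$, whenever $X$ dominates $S$, is non-degenerate, and has $X^\circ\ne\emptyset$.

We do not prove the Relative Bogomolov Conjecture over a base that is not special. Our argument needs many Hecke translates of $X$ inside one abelian scheme, and it is the Shimura hypothesis that provides them.

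\subsection{Outline of the Proof and Organization of the Paper}
Suppose that Theorem~\ref{thm:RBC}(i) fails for $X$. We reach a contradiction in three parts.

\medskip
\textbf{Part 1: The Betti Image Has No Translation Symmetry.}
In \S\ref{sec:minimal} we take $g$ minimal, as in the induction of \cite{GH2}. Gao's Ax--Schanuel Theorem then shows that the image of $X$ under the Betti map is not invariant under translation along any real line. We deduce that its affine images overlap very little.

\medskip
\textbf{Part 2: Hecke Translates Are Congruent.}
A special subvariety is stable under the canonical lift of Frobenius at a suitable prime $p$; see Noot \cite{No} and Moonen \cite{Mo}. In \S\ref{sec:hecke} we use this to construct arbitrarily many small subvarieties that have branches congruent to one another modulo $p$. This is a form of the Eichler--Shimura relation. After multiplication by a power $N$ of $p$, the congruence holds modulo $N$.

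\medskip
\textbf{Part 3: An Interpolation Determinant.}
By Part 1, these subvarieties can be separated using a line bundle whose fiber degree is polynomial in $N$ and whose height at small points is bounded independently of $N$. We prove this in \S\ref{sec:interpolation} and estimate Taylor coefficients in \S\ref{sec:size}. In \S\ref{sec:determinant} we obtain a non-zero determinant that violates the product formula. The remaining statements are deduced in \S\ref{sec:application}.

\medskip
Several of the ideas are classical. Lower bounds for heights from Frobenius congruences go back to Dobrowolski \cite{Do}. Congruences were applied to the Bogomolov problem in a fixed group by Bombieri and Zannier \cite{BZ}, Amoroso and David \cite{AD}, and Galateau \cite{Gal}. Congruences whose modulus grows under iteration appear in Mello's work \cite{Me} on the Lehmer problem. Replacing a zero estimate by a comparison of two Hilbert functions is an idea of Amoroso and Viada \cite{AV}, and interpolation determinants are due to Laurent \cite{Lau}. We bound Seshadri constants with singular metrics on disjoint balls, following Demailly \cite{De} and Lazarsfeld \cite{Laz}.

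\section{Notation}

We view $\Qbar$ inside $\C$. Let $\pi\colon\fA_g\to\bA_g$ be the universal principally polarized abelian variety with symplectic level-$3$ structure.

\subsection{The Betti Map}
Put $V=\R^{2g}$. We regard the Siegel space $\mathfrak H$ as the set of complex structures on $V$ polarized by the standard symplectic form, and write $\dist$ for its invariant distance. There is a uniformization
\[
u\colon V\times\mathfrak H\to\fA_g(\C),
\]
and we denote the two projections of $V\times\mathfrak H$ by $\beta$ and $\tau$. The first is the \emph{Betti map}. Its fibers are complex submanifolds, and its differential at $x$ is complex linear for the complex structure $\tau(x)$ on $V$. A subvariety is \emph{non-degenerate} if $\beta$ is an immersion at some smooth point of its preimage.

The group $\mathbf P=V\rtimes\mathrm{GSp}_{2g}(\R)^+$ acts holomorphically by $(t,\gamma)(v,\tau)=(\gamma v+t,\gamma\tau)$. The polarization defines a norm $|\cdot|_\tau$ on $V$. If $\gamma$ has multiplier $q$, then $|\gamma v|^2_{\gamma\tau}=q|v|^2_\tau$.

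\subsection{Heights and Equidistribution}\label{sec:embedding}
Let $Z\subseteq\bA_g$ be an irreducible closed subvariety over $\Qbar$. We take a smooth affine dense open $S\subseteq Z$ over which the Lie algebra of $\cA=\pi^{-1}(S)$ is free. Fix an immersion $\cA\subseteq\PP^M$ such that $\cO(1)|_\cA$ is symmetric, rigidified, and induces a multiple of the polarization. Let $h$ be the absolute Weil height on $\PP^M$ and $\hat h$ the associated N\'eron--Tate height. The Silverman--Tate estimate \cite[Appendix~A]{DGH1} reads
\begin{equation}\label{eq:ST}
|h(P)-\hat h(P)|\le c\,(1+h_S(\pi(P))).
\end{equation}
The canonical metric on $\cO(1)|_\cA$ has curvature $\omega=\omega_\FS+dd^cf_0$, with $f_0$ smooth. We normalize $dd^c\log|z|=\delta_0$ on $\C$. The form $u^*\omega$ is the pullback by $\beta$ of a multiple of the symplectic form, and we scale $|\cdot|_\tau$ to match it. In particular $[n]^*\omega=n^2\omega$.

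Let $\tilde L=\lim 4^{-l}[2^l]^*\cO(1)$ be the nef geometric adelic line bundle of \cite[\S6.1]{YZ}. Pullback by an isogeny that multiplies the polarization by $q$ multiplies $\tilde L$ by $q$, up to torsion. Tate's telescoping sum yields an ample line bundle $\mathcal M$ on a compactification of $S$ with
\begin{equation}\label{eq:tate}
\tilde L-\pi^*\mathcal M\le\cO(1)\le\tilde L+\pi^*\mathcal M,
\end{equation}
meaning that the differences are effective.

\begin{theorem}[{\cite[Theorem~1.6]{DGH1}, \cite[\S\S3.6, 5.4, 6.2]{YZ}}]\label{thm:equi}
Let $X\subseteq\cA$ be a non-degenerate subvariety of dimension $d$ over a number field $F$, dominating $S$. Then $\tilde L|_X$ is big. For a generic sequence in $X(\Qbar)$ along which $\hat h\to0$, the following holds.
\begin{enumerate}
\item[(i)] The height $h_S\circ\pi$ is bounded on the sequence.
\item[(ii)] At each finite place $\fp$ of $F$, the Galois orbits equidistribute in the Berkovich space of $X$ to a probability measure $\mu_\fp$. The measure $(\tilde L^d\cdot X)\mu_\fp$ is the weak limit of the Chambert-Loir measures of the model metrics $4^{-l}[2^l]^*\cO(1)$.
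\end{enumerate}
\end{theorem}

\subsection{Weakly Special Subvarieties}
Let $X\subseteq\fA_g$ be irreducible and closed, with $\pi(X)=Z$. Abelian subschemes $\cB\subseteq\cA$ are allowed to exist only over a finite cover of a dense open subset of $Z$; we then replace $X$ by a component of its preimage. Write $g_\cB$ for the relative dimension of $\cB$. Up to isogeny $\cA/\cB$ is a pullback of $\fA_{g-g_\cB}$, and we let $X_\cB\subseteq\fA_{g-g_\cB}$ be the closure of the image of $X$. If $X$ is small, or generates, then so does $X_\cB$. Abelian subschemes and quotients of a family of Shimura type are of Shimura type, since they come from representations of the same generic Mumford--Tate group.

We write $Y^\ws$ for the smallest weakly special subvariety of $\fA_g$ containing an irreducible $Y$, and $g(Y)=\dim Y^\ws-\dim\pi(Y^\ws)$. Fix an irreducible component $\tilde X$ of $u^{-1}(X)$. Let $\Gamma_X$ be its stabilizer in the deck group, and let $\mathbf N$ be the identity component of the Zariski closure of $\Gamma_X$.

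\begin{theorem}[Andr\'e, Gao]\label{thm:gao}
We keep the notation above.
\begin{enumerate}
\item[(i)] If $V\subseteq\mathbf N(\R)$, then $g(X)=g$. Otherwise there is $\cB\ne\cA$ such that the image of $X$ in $\cA/\cB$ is the sum of a torsion section and a constant section of an isotrivial abelian subscheme.
\item[(ii)] Let $\tilde Y\subseteq V\times\mathfrak H$ be irreducible and complex analytic, and let $Y$ be the Zariski closure of $u(\tilde Y)$. If $\tilde Y$ lies in a semi-algebraic complex analytic set $E$, then $\dim E+\dim Y\ge\dim\tilde Y+\dim Y^\ws$.
\item[(iii)] Suppose $g(X)=g>\dim X$. If the irreducible $Y\subseteq X$ with $\dim Y\ge\max\{1,g(Y)\}$ have Zariski dense union, then $\dim X_\cB\le\dim X-g_\cB$ for some $\cB\ne0$.
\item[(iv)] If $X$ generates $\cA$, the generic real rank of $\beta|_{\tilde X}$ is $2\min_\cB(\dim X_\cB+g_\cB)$.
\end{enumerate}
\end{theorem}

For (i) see \cite{An}, \cite{Ga1}, and \cite[\S5]{Ga3}. Part (ii) is the weak form of the Ax--Schanuel Theorem \cite{Ga2}. Part (iii) is \cite[Theorem~8.1]{Ga3} with $t=1$, and (iv) is \cite[Theorem~1.1]{Ga3}.

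\section{A Minimal Counterexample}\label{sec:minimal}

Until the end of \S\ref{sec:determinant} we assume that Theorem~\ref{thm:RBC}(i) is false. After applying an isogeny and the modular map, we have a small $X\subseteq\fA_g$ that generates, such that $Z=\pi(X)$ is special and $\dim X<g$. We take $g$ minimal and put
\[
d=\dim X,\qquad e=\dim Z\le d,\qquad D=e+g=\dim\cA.
\]
Let $\tilde Z\subseteq\mathfrak H$ be the component of the preimage of $Z$ below $\tilde X$, and let $G$ be its generic Mumford--Tate group.

\begin{lemma}\label{lem:nosym}
We have $V\subseteq\mathbf N(\R)$, so $d\ge1$. Moreover $X$ is non-degenerate, and no non-zero vector of $V$ is tangent to the Betti image at all points of a non-empty open subset of $\tilde X$.
\end{lemma}
\begin{proof}
The N\'eron--Tate height is constant on a section as in Theorem~\ref{thm:gao}(i). As $X$ is small, such a section would be torsion, whereas $X$ generates. Hence $V\subseteq\mathbf N(\R)$ and $g(X)=g$.

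Consider the smooth points $x\in\tilde X$ at which $\beta|_{\tilde X}$ has maximal rank, say $2(d-f)$. Let $W$ be the intersection of the spaces $d\beta(T_x\tilde X)$. By analytic continuation we get the same $W$ if $x$ only runs over a non-empty open set. We must show $W=0$ and $f=0$.

The space $W$ is stable under the image $\mathbf N_0$ of $\mathbf N$ in $\mathrm{GSp}_{2g}$. This is the connected monodromy group of $Z$. It is normal in $G$, and $\mathbf N_0(\R)^+$ acts transitively on $\tilde Z$. Each complex structure $\tau\in\tilde Z$ is an element of $G(\R)$. Therefore $\tau W$ is also stable under $\mathbf N_0$, and so is independent of $\tau\in\tilde Z$. Since $d\beta(T_x\tilde X)$ is stable under $\tau(x)$, we find $\tau W=W$. Thus $\dim_\R W=2w$ is even, and $(v+W)\times\tilde Z$ is complex analytic for all $v$.

Suppose $w+f>0$. Let $\tilde Y$ be the component through $x$ of $\tilde X\cap((\beta(x)+W)\times\tilde Z)$. It has dimension $w+f$. Apply Theorem~\ref{thm:gao}(ii), taking for $E$ the part of $(\beta(x)+W)\times\tilde Z$ above a component of the preimage of $\pi(Y^\ws)$. We get
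\[
w+\dim\pi(Y^\ws)+\dim Y\ge w+f+\dim Y^\ws.
\]
So $\dim Y\ge\max\{1,g(Y)\}$. As $x$ varies, Theorem~\ref{thm:gao}(iii) gives $\cB\ne0$ with $\dim X_\cB\le d-g_\cB<g-g_\cB$. Then $X_\cB$ contradicts the minimality of $g$.
\end{proof}

Near a point $x$ where $\beta|_{\tilde X}$ is an immersion, its image is a real analytic manifold $\Sigma$ of dimension $2d$. Let $\jet^k(x)$ be the $k$-jet of $\Sigma-\beta(x)$ at the origin. It is a point of the manifold of $k$-jets of submanifolds of $V$ through $0$, on which $\mathrm{GL}(V)$ acts.

\begin{lemma}\label{lem:patch}
There are $k\ge2$ and a coordinate ball $U'$ in the smooth locus of $\tilde X$, lying above $S$, with the following properties.
\begin{enumerate}
\item[(i)] The maps $u$, $\beta$, and $\jet^{k-1}$ are embeddings on $U'$.
\item[(ii)] No element $\ne1$ of $\mathbf P$ maps a non-empty open subset of $U'$ into $U'$.
\end{enumerate}
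\end{lemma}
\begin{proof}
Write $\Sigma$ near $\beta(x)$ as the graph of a function $\varphi$ over its tangent space. If a tangent vector $v$ lies in the kernel of $d\jet^k$ for all $k$, then all derivatives of $\partial_v\varphi$ vanish at $0$. So $v$ is everywhere tangent to $\Sigma$, and $v=0$ by Lemma~\ref{lem:nosym}. This gives (i) on a relatively compact ball.

Let $\mathfrak h$ be the Lie algebra of the stabilizer of $\tilde X$ in $\mathbf P$. It is normalized by $\Gamma_X$, hence by $V$. So $[\mathfrak h,V]\subseteq\mathfrak h\cap V$, which is zero by Lemma~\ref{lem:nosym}. It follows that $\mathfrak h=0$, and the stabilizer is countable. The elements that map some open subset of the ball into the ball lie in this stabilizer. They form a set definable in $\R_{\mathrm{an}}$, which is therefore finite.

The affine span of $\beta(\tilde X)$ is stable under $\Gamma_X$, so it is $V$. Hence no element $\ne1$ fixes an open subset of $\tilde X$ pointwise. We obtain (ii) by shrinking the ball around a point moved by each of the finitely many elements $\neq 1$ above.
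\end{proof}

Fix a smaller concentric ball $U$, relatively compact in $U'$. The form $\omega$ is K\"ahler on $U'$, and we measure lengths and volumes on $U$ with it. The exponent in the next lemma does not depend on $\cG$; this will be essential.

\begin{lemma}\label{lem:overlap}
Put $\kappa_0=3^k+1$. Let $\cG\subseteq\mathrm{GSp}_{2g}(\R)^+$ be finite. There are $\delta_0,C>0$ and a compact $K\subseteq U$ with $\vol K\ge\frac34\vol U$, avoiding any given closed null set, such that the following holds for all small $\epsilon>0$. Let $\gamma\in\cG$ and $t\in V$ satisfy $\gamma\ne1$ or $|t|\ge\epsilon^{1/2}$. Then the set of $x\in K$ for which some $x'\in K$ satisfies
\begin{equation}\label{eq:overlap}
\dist(\gamma\tau(x),\tau(x'))\le\delta_0,\qquad|\gamma\beta(x)+t-\beta(x')|\le\epsilon^{\kappa_0}
\end{equation}
has volume at most $C\epsilon$.
\end{lemma}
\begin{proof}
For $\gamma\ne1$, let $B_\gamma$ be the compact set of $x\in\overline U$ such that $\tau(x')=\gamma\tau(x)$ and $\jet^k(x')=\gamma\jet^k(x)$ for some $x'\in\overline U$. We claim that $B_\gamma$ is a null set, by an argument familiar from \'E.~Cartan's theory of moving frames.

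If it is not, these equations have a real analytic solution $x\mapsto x'$ on an open subset of $U'$. This gives a map $\chi\colon\gamma\beta(x)\mapsto\beta(x')$ from a piece of $\gamma\Sigma$ to $\Sigma$ that preserves $k$-jets. The $k$-jet at a point determines the tangent space, as a subspace of $V$, together with the differential of $\jet^{k-1}$ on it. This differential is injective. By the chain rule $d\chi$ is the identity, so $\chi$ is a translation. Then an element of $\mathbf P$ with linear part $\gamma$ contradicts Lemma~\ref{lem:patch}(ii). The claim follows.

Take $K$ disjoint from all $B_\gamma$. By compactness we may choose $\delta_0$ so that the first condition in \eqref{eq:overlap} keeps $\gamma\jet^k(x)$ and $\jet^k(x')$ a fixed distance apart if $\gamma\ne1$. If $\gamma=1$, the second condition and Lemma~\ref{lem:patch}(i) show that they are at distance $\gg\epsilon^{1/2}$.

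Let $\rho\colon V\to\R^{2g-2d}$ be smooth with compact support, and near $\beta(\overline U)$ a submersion with zero set $\Sigma$. Put $\rho_t(x)=\rho(\gamma\beta(x)+t)$. Its derivatives in the coordinates of $U$ are bounded independently of $t$. If \eqref{eq:overlap} holds, then $|\rho_t(x)|\ll\epsilon^{\kappa_0}$. Some derivative of order at most $k$ exceeds $\epsilon$ at $x$, for otherwise the two jets would be at distance $O(\epsilon)$.

Put $\epsilon_l=\epsilon^{3^{k-l}}$, and let $l$ be least such that a derivative of order $l$ exceeds $\epsilon_l$ at $x$. Then $1\le l\le k$. So there are a derivative $\varphi$ of a component of $\rho_t$ and a coordinate direction $\partial$ with
\[
|\varphi(x)|\le\epsilon_l^3,\qquad|\partial\varphi(x)|>\epsilon_l.
\]
Cut each line in this direction into $O(\epsilon_l^{-1})$ intervals on which $\partial\varphi$ varies by at most $\epsilon_l/2$. Each interval contains a set of length $O(\epsilon_l^2)$ of such points. Their total volume is thus $O(\epsilon_l)=O(\epsilon)$.
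\end{proof}

\section{Hecke Translates Modulo $p$}\label{sec:hecke}

From now on we write $X$ for $X\cap\cA$. Fix a generic sequence in $X(\Qbar)$ along which $\hat h\to0$.

\subsection{Choosing the Prime}
Fix a CM point $s_0\in S(\Qbar)$, with fiber $A_0$. Let $F\ni e^{2\pi i/3}$ be a number field over which $X$, $S$, the immersion, $s_0$, and the endomorphisms of $A_0$ are defined. We take $F$ so large that it contains the normal closures of the CM fields of $A_0$, and that Galois acts on the Tate modules of $A_0$ through its Mumford--Tate torus.

Let $p$ be a large prime that splits completely in $F$, and let $\fp\mid p$. Then $S\subseteq\bA_g$ and $\cA\subseteq\PP^M$ extend to smooth locally closed subschemes over $\cO_{F_\fp}=\Z_p$, and $s_0$ is integral. A dense open subset of $X$ extends to $\mathcal X\subseteq\cA$, smooth over the model of $S$. We may assume that all these have geometrically irreducible special fibers. Let $\xi$ be the point of the Berkovich space of $X$ that reduces to the generic point of the special fiber $X_\fp$ of $\mathcal X$.

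\begin{lemma}\label{lem:mass}
If $p$ is large, then $\theta_0=\mu_\fp(\{\xi\})$ is positive.
\end{lemma}
\begin{proof}
The measure of $4^{-l}[2^l]^*\cO(1)$ has mass $4^{-ld}([2^l]^*\cO(1))^d\cdot X_\fp$ at $\xi$. These masses converge to $\tilde L^d\cdot X_\fp$. As $\{\xi\}$ is compact, it suffices to show that $\tilde L$ is big on $X_\fp$.

Since $\tilde L|_X$ is big, \eqref{eq:tate} gives $l$ such that $[2^l]^*\cO(1)-\pi^*\mathcal M$ is big on a projective model of $X$. It stays big modulo almost all primes. The bounds \eqref{eq:tate} also persist modulo almost all primes, because they come from a single comparison of $[2]^*\cO(1)$ with $\cO(4)$. So $4^l\tilde L\ge[2^l]^*\cO(1)-\pi^*\mathcal M$ is big on $X_\fp$.
\end{proof}

We fix such a prime. By the theory of complex multiplication \cite{ST}, the Frobenius endomorphism of $A_0$ modulo $\fp$ lifts to an endomorphism $\varpi$ of $A_0$ that lies in the Mumford--Tate torus. So $\varpi\in G(\Q)$. It has multiplier $p$, respects the level structure, and fixes a point of $\tilde Z$ above $s_0$. In particular it preserves $\tilde Z$.

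On the Lie algebra of $A_0$ over $\Z_p$, the action of $\varpi$ is zero modulo $p$. Hence the eigenvalues of $\varpi$ have $\fp$-adic valuation $1$ on the Hodge component $V^{-1,0}$ and valuation $0$ on $V^{0,-1}$. So $A_0$ has ordinary reduction. Moreover, $\mathrm{Ad}\,\varpi$ is semisimple on $\mathrm{Lie}\,G$, with $e$ eigenvalues of valuation $1$, with $e$ of valuation $-1$, and with all others units.

From here on, $c_1,c_2,\dots$ denote positive constants depending only on the data fixed so far. They never depend on the parameters $J,T,N,m$ introduced below.

\subsection{The Correspondences}
Let $\mathcal T_i$ be the moduli space of pairs consisting of a point of $\bA_g$ and a maximal isotropic subgroup of the $p^i$-torsion of its fiber. It has two finite \'etale maps $a,a'\colon\mathcal T_i\to\bA_g$ and a tautological isogeny $a^*\fA_g\to a'^*\fA_g$ of multiplier $p^i$. Let $S_i$ be the connected component of $a^{-1}(S)$ through $(s_0,\ker(p/\varpi)^i)$. It is defined over $F$. As $\varpi$ preserves $\tilde Z$, we have $a'(S_i)\subseteq Z$, and $a'\colon S_i\to Z$ is \'etale above $S$.

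\begin{lemma}\label{lem:degree}
We have $\deg(S_i/S)\le c_1p^{ie}$ for all $i\ge0$.
\end{lemma}
\begin{proof}
The degree is the size of the monodromy orbit of the lattice $(\varpi/p)^i\Z^{2g}$, which differs from $\Z^{2g}$ only at $p$. A subgroup of finite index of the monodromy group lies in $G(\Q)$. So it suffices to bound $[H:H\cap\varpi^iH\varpi^{-i}]$ for one small compact open subgroup $H\subseteq G(\Q_p)$. Take $H=\exp\mathfrak k$, where $\mathfrak k$ is a small lattice, the direct sum of three lattices on which $\mathrm{Ad}\,\varpi$ acts as $p^{-1}$, $1$, and $p$ times an automorphism. The index is then at most $[\mathfrak k:\mathfrak k\cap\mathrm{Ad}(\varpi^i)\mathfrak k]=p^{ie}$.
\end{proof}

Let $J\ge1$ be an integer. For $0\le i\le J$ put $X_i=X\times_SS_i$, and let
\[
\psi_i\colon\cA\times_SS_i\to\pi^{-1}(Z)
\]
be $[p^{J-i}]$ composed with the tautological isogeny. Its multiplier is $q_i=p^{2J-i}$. We use $\psi_i$ only on the dense open set that it maps into $\cA$; there it is \'etale.

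Let $\Omega$ be a complete algebraically closed extension of $F_\fp$ with a point $x_\xi\in X(\Omega)$ above $\xi$. Let $\cO$ be its valuation ring. We call a point $x\in X_i(\Omega)$ above $x_\xi$ \emph{good} if $\psi_i(x)$ lies in $\cA(\cO)$ and is congruent modulo $p$ to a point of $\psi_J(X_J(\Omega))$ in the same fiber.

\begin{proposition}\label{prop:congruence}
For each $0\le i\le J$, the variety $X_i$ has at least $p^{ie}$ good points.
\end{proposition}
\begin{proof}
On the $p$-adic completion of the ordinary locus of $\bA_g$, division by the connected part of the $p$-torsion defines a lift $\phi$ of Frobenius. Let $\mathrm{Fr}^i\colon\fA_{g,s'}\to\fA_{g,\phi^i(s')}$ be the quotient isogeny, and define $\mathrm{Ver}^i$ by $\mathrm{Ver}^i\circ\mathrm{Fr}^i=[p^i]$. Then
\[
\eta_i(s')=(\phi^i(s'),\ker\mathrm{Ver}^i)
\]
is a rigid analytic section of $a'$. It sends $s_0$ to the base point of $S_i$. Since $a'$ is \'etale and identifies the germs of $S_i$ and $S$ at these points, $\eta_i$ maps the germ of $S$ at $s_0$ into $S_i$.

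Let $\mathcal S$ be the $p$-adic completion of an affine ordinary open subset of the model of $S$ that contains $s_0$. Its ring is a domain, so $\eta_i$ maps its entire generic fiber into the Zariski closure of $S_i$. It follows that $\phi$ restricts to a lift of Frobenius on $\mathcal S$. Thus $\phi^i$ is finite and flat of degree $p^{ie}$ on $\mathcal S$. It is unramified on the generic fiber, as $\phi^i=a\circ\eta_i$. Hence $s=\pi(x_\xi)$ has $p^{ie}$ preimages $s'\in\mathcal S(\cO)$. They give $p^{ie}$ distinct points $(x_\xi,\eta_i(s'))$ of $X_i$, and we claim that these are good.

Modulo $p$, the isogeny $\mathrm{Fr}^i$ is the relative Frobenius. As $\mathcal X$ is defined over $\Z_p$, it restricts to the relative Frobenius $\mathcal X_{s'}\to\mathcal X_s$ modulo $p$. This map is surjective on $\cO/p$-points: in \'etale coordinates it raises to the power $p^i$, and every element of $\cO/p$ is such a power. By smoothness there is $x'\in\mathcal X_{s'}(\cO)$ with $\mathrm{Fr}^i(x')\equiv x_\xi$. Again by smoothness, there is $x''\in\mathcal X_{\phi^J(s')}(\cO)$ with $x''\equiv\mathrm{Fr}^J(x')$. In the fiber above $s'$ we obtain
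\[
[p^{J-i}]\mathrm{Ver}^i(x_\xi)\equiv[p^J]x'\equiv\mathrm{Ver}^J(x'')\pmod p.
\]
The right side is $\psi_J(x'',\eta_J(s'))$.
\end{proof}

Let $X_\alpha$ run over those $F$-irreducible components of $X_0,\dots,X_J$ for which the proportion of good points above $x_\xi$ is at least $1/(2c_1)$. We write $i(\alpha)$ for the corresponding index $i$, put $\psi_\alpha=\psi_{i(\alpha)}$, and let $n_\alpha$ be the degree of $X_\alpha$ over $X$. By Lemma~\ref{lem:degree}, the discarded components of $X_i$ carry at most $p^{ie}/2$ good points. So $\sum_{i(\alpha)=i}n_\alpha\ge p^{ie}/2$. As $d\ge e$, we conclude
\begin{equation}\label{eq:many}
\sum_\alpha n_\alpha q_{i(\alpha)}^d\ge\frac12\sum_{i=0}^Jp^{ie+(2J-i)d}\ge\frac J2\,p^{J(d+e)}.
\end{equation}

\section{Interpolation on the Hecke Translates}\label{sec:interpolation}

Let $N$ be a power of $p$. Put $\kappa=(2g+1)\kappa_0+1$, and let $n$ be the power of $2$ with $N^\kappa\le n<2N^\kappa$. For $x\in X_\alpha$ we write
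\[
y(x)=[N]\psi_\alpha(x).
\]
We evaluate bihomogeneous forms on $\PP^M\times\PP^M$ at $(z,[n]z)$ for $z\in\cA$. In this way a form of bidegree $(bm,m)$ is a section of $H^{\otimes m}$, where $H=\cO(b)\otimes[n]^*\cO(1)$. The letter $C$ denotes constants that may depend on $J$, but not on $N$ or $m$.

\begin{proposition}\label{prop:interpolation}
For each $J$ there is an integer $b\ge1$ with the following property. For all large $N$ there is a finite set of complex points $x$ of $\bigsqcup_\alpha X_\alpha$, of cardinality
\begin{equation}\label{eq:count}
R_0\ge c_2\,J\,p^{J(d+e)}(nN)^{2d},
\end{equation}
such that the $y(x)\in\cA$ are distinct and such that, for all large $m$, the forms of bidegree $(bm,m)$ surject onto $\bigoplus_xH^{\otimes m}\otimes\cO_{\cA,y(x)}/\mathfrak m_{y(x)}^m$.
\end{proposition}
\begin{proof}
\emph{Step 1: The sheets.} Above $u(U)$, the variety $X_\alpha$ has $n_\alpha$ sheets. On a sheet $\nu$ the map $\psi_\alpha$ is $u(x)\mapsto u(g_\nu x)$, for an integral symplectic similitude $g_\nu$ with multiplier $q_\nu=q_{i(\alpha)}$. Distinct sheets, over all $\alpha$, have distinct lattices $g_\nu^{-1}\Z^{2g}$.

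Let $\cG$ be the finite set of all $g_{\nu'}^{-1}\gamma_0g_\nu$, where $\gamma_0$ is in the deck group of $\mathfrak H\to\bA_g(\C)$ and $\gamma_0g_\nu\tau(\overline U)$ is within distance $1$ of $g_{\nu'}\tau(\overline U)$. Such a product equals $1$ only if $\nu=\nu'$. Take $K$ and $\delta_0$ from Lemma~\ref{lem:overlap}, with $K$ avoiding the points that some sheet maps outside $\cA$. The images of $K$ under all sheets then lie above the interior of a compact set $Q\subseteq S(\C)$ that does not depend on $N$.

For $y=u(v,\tau)$ above the interior of $Q$, consider the box
\[
B(y)=\cA\cap u\bigl(\{(v',\tau'):|v'-v|_\tau<r,\ \dist(\tau',\tau)<\delta\}\bigr).
\]
Here $r=c_3/n$, where $c_3$ will be chosen in Step 3 in terms of $D$ alone. The number $\delta<\min\{\delta_0,1\}/2$ is small and independent of $N$.

\emph{Step 2: Many disjoint boxes.} Suppose that the boxes around $u(Ng_\nu x)$ and $u(Ng_{\nu'}x')$ meet, where $x,x'\in K$. Then there are $\gamma\in\cG$ and $t\in(Np^{2J})^{-1}\Z^{2g}$ with $|t|\le C$ such that $\dist(\gamma\tau(x),\tau(x'))\le2\delta$ and
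\begin{equation}\label{eq:meet}
|\gamma\beta(x)+t-\beta(x')|_{\tau(x')}\le\frac{3r}{N\sqrt{q_{\nu'}}}.
\end{equation}
Put $\epsilon=N^{-2g-1}$. For large $N$, inequality \eqref{eq:meet} implies \eqref{eq:overlap}, and $|t|\ge\epsilon^{1/2}$ if $t\ne0$. There are at most $CN^{2g}$ pairs $(\gamma,t)$. By Lemma~\ref{lem:overlap}, the $x$ that occur with some $(\gamma,t)\ne(1,0)$ fill a volume at most $C/N$. We remove them and keep a set $K_N$ with $\vol K_N\ge\frac12\vol U$.

For each sheet $\nu$, choose a maximal subset of $K_N$ whose points are at mutual distance at least $10r/(N\sqrt{q_\nu})$. The balls of this radius cover $K_N$, so the subset has at least $c_4q_\nu^d(nN)^{2d}$ elements. Two chosen points cannot satisfy \eqref{eq:meet} with $(\gamma,t)=(1,0)$ and $\nu=\nu'$ unless they coincide, since the metric on $U$ at $x'$ is the pullback of $|\cdot|_{\tau(x')}$ by $\beta$. So all the boxes are disjoint. Summing over the sheets and using \eqref{eq:many} gives \eqref{eq:count}.

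\emph{Step 3: A singular metric.} Recall $\omega=\omega_\FS+dd^cf_0$. Let $\chi$ be a smooth function on a compact neighborhood $Q'$ of $Q$, very large on $Q$ and very negative near the boundary of $Q'$. Put $f_1=\max\{f_0+\chi\circ\pi,0\}$ above $Q'$ and $f_1=0$ elsewhere. Let $\omega_S$ be the invariant K\"ahler form on $S$. Above $Q'$, both $\pi^*\omega_S$ and $\pm\pi^*dd^c\chi$ are bounded by a multiple of $\omega_\FS$, and both are invariant under $[n]$. So for any $b'>0$ we can choose $b$, independently of $n$, such that the current
\[
\Theta=b\,\omega_\FS+[n]^*(\omega_\FS+dd^cf_1)
\]
is positive on $\cA$ and at least $n^2\omega+b'\pi^*\omega_S$ above the interior of $Q$.

On $B(y)$ we use holomorphic coordinates $(\zeta,s)$. Here $s$ is a coordinate system on $S$, and $\zeta$ expresses $v'-v$ in a holomorphic frame of the Lie algebra; both are orthonormal at the center. The form $\omega$ is invariant under translations of $V$ and homogeneous of degree $2$ under dilations. Hence, in the coordinates $(\zeta/r,s/\delta)$, the form $r^{-2}\omega$ does not depend on $r$. As $\delta\to0$ it converges uniformly to the Euclidean form in the first group of variables. So for small $\delta$, and then large $b'$, the box contains the ball of radius $1/2$ in these coordinates, and there $\Theta$ is at least $c_3^2/2$ times the Euclidean form.

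Fix a function on $\C^D$, compactly supported in that ball, smooth away from $0$, and equal to $2\log|\cdot|$ near $0$. Its $dd^c$ is bounded below by a fixed negative multiple of the Euclidean form. We choose $c_3$ so large that $c_3^2/2$ exceeds the absolute value of this multiple, and add one copy of the function to the potential of $\Theta$ in each box.

Let $\mathcal W\subseteq\PP^M\times\PP^M$ be the closure of the graph of $[n]$ on $\cA$. We have constructed a semipositive metric on the ample line bundle $H=\cO(b,1)|_{\mathcal W}$. It is continuous except at the points $y(x)$, where it has logarithmic poles with coefficient $2$. Therefore every curve in $\mathcal W$ has $H$-degree at least twice the sum of its multiplicities at these points. On the blow-up of the points, with exceptional divisor $E$, the class $H-2E$ is nef, and so $H-E$ is ample. By Serre vanishing, $H^0(\mathcal W,H^{\otimes m})$ surjects onto the jets in question for large $m$. For large $m$ this space is also spanned by the forms of bidegree $(bm,m)$.
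\end{proof}

\section{The Size of Taylor Coefficients}\label{sec:size}

Sums over places $v$ of a number field $F'$ carry the weights $n_v=[F'_v:\Q_v]/[F':\Q]$. For a tuple $f$ of power series over $F'$, with coefficients $f_\lambda$, put
\[
\sigma_v(f)=\sup_{\lambda\ne0}\frac{\log^+|f_\lambda|_v}{|\lambda|},\qquad\sigma(f)=\sum_vn_v\sigma_v(f).
\]
If $f'(0)=0$, then $\sigma_v(f\circ f')\le\sigma_v(f)+\sigma_v(f')$ at finite places. At infinite places Cauchy's inequality gives the same bound up to a constant depending only on the numbers of variables. Hence
\begin{equation}\label{eq:compose}
\sigma(f\circ f')\le\sigma(f)+\sigma(f')+O(1).
\end{equation}

A \emph{chart} at a point of a smooth subvariety of projective space consists of a homogeneous coordinate that does not vanish at the point, and a subset of the resulting affine coordinates that, after centering, are local parameters. There are finitely many such choices.

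We use the following form of Eisenstein's theorem. Fix a morphism of smooth quasi-projective varieties over $\Qbar$. Its expansion in affine coordinates and charts at a point $z$ satisfies
\begin{equation}\label{eq:eisenstein}
\sigma\le c\,(1+h(z)),
\end{equation}
with $c$ independent of $z$. The same holds for the local inverse of an \'etale morphism. Indeed, the expansion solves one of finitely many systems of polynomial equations whose Jacobian does not vanish at the point. At each place, Hensel's Lemma or the Implicit Function Theorem solves the system on a polydisc, where the solution varies by at most $1$. The inverse radius is at most a fixed power of the largest among $1$ and the absolute values of the coefficients, the coordinates, and the inverse Jacobian, times a constant at infinite places. Cauchy's inequality and summation over $v$ give \eqref{eq:eisenstein}.

For each $\alpha$ choose a chart of $\cA$ at the generic point of $y(X_\alpha)$, and a homogeneous coordinate that does not vanish identically on $[n]y(X_\alpha)$. We use them to dehomogenize forms and to expand them at $y=y(x)$. Let $f_y$ be the expansion at $y$ of the affine coordinates of $(z,[n]z)$. Let $h_v(y)$ and $h_v([n]y)$ be the logarithms of the largest absolute values of the affine coordinates, including $1$. Put
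\[
B_v(y)=b\,h_v(y)+h_v([n]y)+\sigma_v(f_y).
\]
The Taylor coefficients at $y$ of order less than $m$ of a monomial of bidegree $(bm,m)$ are bounded by
\begin{equation}\label{eq:trivial}
e^{mB_v(y)}\quad\text{if $v$ is finite},\qquad e^{m(B_v(y)+C)}\quad\text{if $v$ is infinite}.
\end{equation}

\begin{lemma}\label{lem:size}
Fix $J$ and $N$. If $x\in X_\alpha(\Qbar)$ lies above a sufficiently late member of our generic sequence, then
\[
\sum_vn_vB_v(y(x))\le c_5\log n+C.
\]
\end{lemma}
\begin{proof}
Let $\bar x\in X$ be the image of $x$. We may assume $\hat h([nN]\bar x)\le1$. By Theorem~\ref{thm:equi}(i) and \eqref{eq:ST}, all points $[2^lN]\bar x$ with $2^l\le n$ have height at most a constant $c_6$. Applying \eqref{eq:compose} and \eqref{eq:eisenstein} to the $\log_2n$ successive doublings shows that the germ of $[n]$ at $[N]\bar x$ has $\sigma\le c_5\log n$.

Let $\mathrm{pr}$ be the projection from $\cA\times_SS_{i(\alpha)}$ to $\cA$. Both $\mathrm{pr}$ and $\psi_\alpha$ are \'etale and commute with $[n]$. So the germ of $[n]$ at $y(x)$ is
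\[
\psi_\alpha\circ\mathrm{pr}^{-1}\circ[n]\circ\mathrm{pr}\circ\psi_\alpha^{-1},
\]
with the middle germ taken at $[N]\bar x$. The other four germs come from morphisms that do not depend on $N$, at points of height at most $C$. They contribute at most $C$ to $\sigma$. Finally $b\,h(y(x))+h([n]y(x))\le C$.
\end{proof}

Note that the coefficient $c_5$ is independent of $J$, although the heights of the fibers containing the $y(x)$ grow with $J$.

\section{The Interpolation Determinant}\label{sec:determinant}

We now prove Theorem~\ref{thm:RBC}(i). Put $\theta=\theta_0/(4c_1)$ and fix an integer $T\ge2$ with
\begin{equation}\label{eq:T}
\frac{(T-1)\theta}{2[F:\Q]}\ge c_5(\kappa+1)+1.
\end{equation}
We will choose $J$, then $N$, then $m$, and only then the points.

\subsection{Forms Vanishing on One Translate}
Let $Y\subseteq\cA$ be the Zariski closure of $[N]\psi_J(X_J)$. Each of its components has dimension $d$ and dominates $S$. By \eqref{eq:tate} we have $H\le(n^2+b)\tilde L+(b+1)\pi^*\mathcal M$, and all these classes are nef. The projection formula and Lemma~\ref{lem:degree} yield, for large $N$,
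\begin{equation}\label{eq:degY}
\deg_HY\le2(nN)^{2d}p^{Jd}\deg(S_J/S)\,(\tilde L^d\cdot X)\le c_7\,p^{J(d+e)}(nN)^{2d}.
\end{equation}

Let $\Lambda$ be the $\Z_p$-module of forms of bidegree $(bm,m)$. Let $\Lambda'\subseteq\Lambda$ consist of those that vanish, as sections on $\cA$, to order at least $Tm$ along $Y$. This is a direct summand. We write $r_0$ for its corank.

\begin{lemma}\label{lem:corank}
We have $r_0\le c_8(Tm)^D\deg_HY$ for large $m$.
\end{lemma}
\begin{proof}
Let $Y'$ be a component of $Y$. As it dominates $S$, we can choose $D-d$ members of a fixed basis of invariant vertical vector fields that are transverse to $Y'$ at its generic point. They commute. A form vanishes to order $Tm$ along $Y'$ if and only if, after dehomogenizing, its derivatives of order less than $Tm$ along these fields vanish on $Y'$. There are at most $(Tm)^{D-d}$ such derivatives.

On a fixed finite affine cover of $\cA$, the vector fields are given by rational functions of bounded degree, and $[n]$ multiplies them by $n$. So each derivative, after clearing a denominator that does not depend on the form, is a form of bidegree $(b\,c_9Tm,c_9Tm)$, for an integer $c_9$. For large $m$, its vanishing on $Y'$ imposes at most $2(c_9Tm)^d\deg_HY'$ linear conditions, by the Hilbert--Samuel formula. We sum over the components.
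\end{proof}

Let $R_0$ be as in Proposition~\ref{prop:interpolation}, and let $R=R_0\binom{m-1+D}{D}$ be the total number of jets there. By \eqref{eq:count}, \eqref{eq:degY}, and Lemma~\ref{lem:corank}, we have $r_0\le c_{10}T^DR/J$. We now fix $J$ so large that
\begin{equation}\label{eq:r0}
r_0\le\theta R/2.
\end{equation}
Let $N$ be large, and then fix $m$ so large that all of the above holds and $\log R\le m$.

\subsection{The Estimate at $\fp$}
\begin{lemma}\label{lem:padic}
Let $x\in X_\alpha(\Omega)$ be good and $y=y(x)$. The Taylor coefficients at $y$ of order less than $m$ of any $\Phi\in\Lambda'$ have absolute value less than
\begin{equation}\label{eq:gain}
N^{-(T-1)m}e^{mB_\fp(y)},
\end{equation}
where $B_\fp$ is computed in $\Omega$ and $|p|=p^{-1}$.
\end{lemma}
\begin{proof}
If a point of an abelian scheme over $\cO$ is zero modulo $p^j$ with $j\ge1$, then its multiple by $p$ is zero modulo $p^{j+1}$. So $y$ is congruent modulo $pN$ to a point $y'\in Y(\Omega)\cap\cA(\cO)$.

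The residue class of $y'$ in the smooth model is an open unit polydisc. On it $\Phi$, divided by the appropriate powers of largest coordinates, is a power series with coefficients in $\cO$ and of order at least $Tm$ at $y'$. So it is bounded by $(pN)^{-Tm}$ at all points congruent to $y$ modulo $pN$.

In our chart, the open polydisc of radius $(pN)^{-1}e^{-\sigma_\fp(f_y)}$ consists of such points. On it the maximal absolute values of the affine coordinates are constant. Cauchy's inequality bounds the coefficients in question by $(pN)^{-(T-1)m}e^{mB_\fp(y)}$.
\end{proof}

Fix a basis of $\Lambda'$. Let $O_\alpha$ be the subset of the Berkovich space of $X_\alpha$ at $\fp$ where our charts are valid and the conclusion of Lemma~\ref{lem:padic} holds for this basis. It is open. Indeed, the finitely many Taylor coefficients are continuous, and $B_\fp$ is lower semicontinuous. It contains the images of the good points.

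The map $X_\alpha\to X$ is finite \'etale. By continuity of roots, $\xi$ has an open neighborhood above each point of which a proportion at least $1/(2c_1)$ of the geometric fiber lies in $O_\alpha$. Now apply Theorem~\ref{thm:equi}(ii) and Lemma~\ref{lem:mass}, and average over the fiber. Above every sufficiently late member of our generic sequence we find $x\in X_\alpha(\Qbar)$ such that
\begin{equation}\label{eq:fraction}
\text{a proportion at least $\theta$ of the conjugates of $x$ over $F$ lies in $O_\alpha$.}
\end{equation}
The points satisfying \eqref{eq:fraction} and the bound in Lemma~\ref{lem:size} form a set stable under $\mathrm{Gal}(\Qbar/F)$. It is Zariski dense in $X_\alpha$.

\subsection{The Product Formula}
The conclusion of Proposition~\ref{prop:interpolation}, for our fixed $m$, is a non-empty Zariski open condition on a tuple in a product of the $X_\alpha$. So it holds for a tuple of $R_0$ algebraic points that satisfy \eqref{eq:fraction} and Lemma~\ref{lem:size}. Let $F'\supseteq F$ be a number field over which they are defined.

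Consider the matrix whose $R$ rows are the Taylor coefficients of order less than $m$ at the points $y(x)$, and whose columns are indexed by the monomials of bidegree $(bm,m)$. It has a non-zero minor $\Delta\in F'$ of size $R$. At every place we can bound $\Delta$ by \eqref{eq:trivial}, with an additional factor $R!$ at the infinite places.

At a place $v\mid\fp$ we do better. Let $R_v$ be the number of rows that belong to points lying in their $O_\alpha$ at $v$. Change the monomial basis of $\Lambda$ to one that extends our basis of $\Lambda'$. Then $\Delta$ is a $\Z_p$-linear combination of maximal minors of the new matrix. In each term of such a minor, at least $R_v-r_0$ of these $R_v$ rows are paired with columns from $\Lambda'$, and so obey \eqref{eq:gain}. Therefore
\[
\log|\Delta|_v\le m\sum_{\text{rows}}B_v(y)-(R_v-r_0)(T-1)m\log N.
\]
By \eqref{eq:fraction} and \eqref{eq:r0} we have
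\[
\sum_{v\mid\fp}n_v(R_v-r_0)\ge\frac{\theta R}{2[F:\Q]}.
\]
We sum over all places, use Lemma~\ref{lem:size} and $\log R!\le Rm$, and divide by $Rm$. The product formula gives
\[
0\le c_5\log n+C-\frac{(T-1)\theta}{2[F:\Q]}\log N.
\]
Now $\log n\le(\kappa+1)\log N$, so \eqref{eq:T} implies $\log N\le C$. Since $C$ is independent of $N$, this is false for large $N$. Theorem~\ref{thm:RBC}(i) follows.\qed

\section{Application to the Height Inequality}\label{sec:application}

\begin{proof}[Proof of Theorem~\ref{thm:RBC}(ii)]
If the torsion points are Zariski dense, then $X$ is small. Conversely, suppose that $X$ is small. Both properties are unaffected by isogenies, by translation by torsion sections, and by passing to a finite cover of a dense open subset of $S$. After these operations we replace $\cA$ by the smallest abelian subscheme containing $X$. There is nothing to prove if this is zero. So we may assume that $X$ generates $\cA$, which is still of Shimura type, and we pass to the image of $X$ in $\fA_g$.

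Every $X_\cB$ is small and generates a family of Shimura type. By part (i) we have $\dim X_\cB\ge g-g_\cB$ for all $\cB$. By Theorem~\ref{thm:gao}(iv), the Betti map is a submersion on a non-empty open subset of $\tilde X$. The preimage of $\Q^{2g}$ is dense in this subset and maps to torsion points. So the torsion points of $X(\C)$ are Zariski dense. Since each $X\cap\ker[l]$ is defined over $\Qbar$, so are the torsion points of $X(\Qbar)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
The Zariski closures of the sets $\{P\in X(\Qbar):\hat h(P)\le\epsilon\}$ decrease with $\epsilon$. So they are all equal to one closed set $X'$ for $0<\epsilon\le\epsilon_0$. Each component of $X'$ is small. If it dominates $S$, its torsion points are dense by Theorem~\ref{thm:RBC}(ii). Otherwise it lies in a fiber, because $\dim S=1$, and is a torsion coset by Zhang's theorem \cite{Zh1}. Hence $X'=X\setminus X^\circ$, and $\hat h>\epsilon_0$ on $X^\circ(\Qbar)$. With $c$ from \eqref{eq:GH} we get
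\[
1+h_S(\pi(P))\le\bigl(c+(1+c)\epsilon_0^{-1}\bigr)\hat h(P)\quad\text{for all }P\in(X^*\cap X^\circ)(\Qbar).
\]

Suppose that an inequality of this form holds on a Zariski open subset of $X$. This subset contains no torsion point, so it lies in $X^\circ$. If it met a generically special subvariety contained in $X$, it would contain all but finitely many points of a curve that is the sum of a torsion multisection and a constant one. On such a curve $\hat h$ is bounded and $h_S\circ\pi$ is not. So the subset also lies in $X^*$.
\end{proof}

\end{document}
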